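\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{question}{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sA}{\mathcal A}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sI}{\mathcal I}
\newcommand{\sK}{\mathcal K}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sR}{\mathcal R}
\newcommand{\sS}{\mathcal S}
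\newcommand{\sT}{\mathcal T}
\newcommand{\sU}{\mathcal U}
\newcommand{\sV}{\mathcal V}
\newcommand{\rH}{\mathrm H}
\newcommand{\rD}{\mathrm D}
\newcommand{\rT}{\mathrm T}
\newcommand{\cC}{\mathsf C}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\At}{\mathrm{At}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tY}{\widetilde Y}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\depth}{\operatorname{depth}}

\begin{document}
\sloppy

\title[Integral Hodge classes on $(2,3)$ fourfolds]{The integral Hodge conjecture for intersections of a quadric and a cubic in $\PP^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
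We prove the integral Hodge conjecture for every smooth complex complete intersection $X$ of a quadric and a cubic in $\PP^6$. First, we represent an arbitrary algebraic class on $X$ by a matrix factorization of a singular cubic sixfold. We modify it along Ulrich bundles on linear sections until it gives a sheaf with obstruction space of dimension at most $h^{3,1}(X)$. Then we deform such sheaves along Hodge loci and conclude by density and monodromy. In particular, the third unramified cohomology group of $X$ vanishes, and the conjecture holds for all Fano fourfolds of Picard number one, index two and genus at least four.
\end{abstract}

\maketitle

\section*{Introduction}

An integral Hodge class on a smooth complex projective variety $X$ is an element of $\rH^{2k}(X,\ZZ)$ whose image in complex cohomology has type $(k,k)$. The integral Hodge conjecture for $X$ asserts that all such classes are algebraic, that is, integral combinations of classes of subvarieties. It has been known to fail in general since \cite{AH62}. In degree four its defect is a birational invariant. For rationally connected $X$, Colliot-Th\'el\`ene and Voisin \cite{CTV12} identified this defect with the unramified cohomology group $\rH^3_{\mathrm{nr}}(X,\QQ/\ZZ)$.

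The defect is zero for uniruled threefolds \cite{Voi06}. For rationally connected fourfolds it is finite \cite{BS83}, but Schreieder showed that it can be non-zero, even in the unirational case \cite{Sch19}. So one would like to know which of the classical Fano fourfolds satisfy the conjecture.

Apart from rational varieties, there are two main groups of positive results. The first uses fibrations. It includes Voisin's theorems on cubic fourfolds and pencils of cubic threefolds \cite{Voi07,Voi13}, and the case of quadric bundles over surfaces \cite{CTV12}. The second uses a K3 category or a hyperk\"ahler variety attached to $X$. It gives new proofs for cubic fourfolds \cite{MO20,BLM21} and Perry's theorem for Gushel--Mukai fourfolds \cite{Per22}. These two families have $h^{3,1}=1$.

Here we consider intersections of a quadric and a cubic in $\PP^6$, which have $h^{3,1}=8$. A very general one is not stably rational, by Nicaise and Ottem \cite{NO22}. We prove:

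\begin{mainthm}\label{main1}
Let $X\subset \PP^6_\CC$ be a smooth complete intersection of a quadric and a cubic. Then every integral Hodge class on $X$ is algebraic. Hence $\rH^3_{\mathrm{nr}}(X,\QQ/\ZZ)=0$.
\end{mainthm}

No genericity is assumed, and the quadric may be singular. Together with known results, this gives the following.

\begin{cor*}
The integral Hodge conjecture holds for every smooth complex Fano fourfold of Picard number $1$, index $2$ and genus $g\ge 4$.
\end{cor*}

Indeed, curve classes on Fano fourfolds are treated in \cite{HV11}, so only degree four matters, and we can go through the classification of \cite{Muk89,Mel99}. For $g\ge 7$ the fourfold is rational, see \cite{KP21}. For $g=6$ it is a Gushel--Mukai fourfold. For $g=5$ it is an intersection of three quadrics, hence birational to a quadric bundle over $\PP^2$ \cite{Bea77}. The remaining case $g=4$ is Theorem \ref{main1}.

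\medskip

The proof is modelled on a familiar operation on surfaces. For a vector bundle $\sE$ on a surface, the obstruction space $\Ext^2(\sE,\sE)$ is dual to the space of Higgs fields $\sE\to\sE\otimes\omega$. After elementary modifications at enough general points, only the scalar Higgs fields survive. The modified sheaf then deforms wherever its first Chern class stays of Hodge type. This device appears in the work of Artamkin \cite{Art91}, and a variant of it is central to de Jong's period-index theorem \cite{dJ04}.

To find an analogue for $X=\{q=c=0\}$, we pass to the cubic sixfold $Y=\{x_0q+c=0\}$. It has one singular point, whose blow-up $\tY$ is also the blow-up of $\PP^6$ along $X$. For graded matrix factorizations of the equation of $Y$, the obstructions are again controlled by Higgs fields, which are now morphisms $E\to E(1)$.

Two difficulties arise. First, distinct points of $Y$ have non-zero $\Ext^2$ in this category, so modifying at points creates new obstructions. We replace points by the rank $6$ Ulrich bundles of Faenzi and Kim \cite{FK22} on cubic fourfold sections of $Y$. As matrix factorizations, these degenerate to two copies of a point. Hence they detect every Higgs field that points detect, while two general ones have no $\Ext^2$ between them. Second, the Higgs fields of the factorization defined by a surface in $X$ need not be visible at general points. We remedy this by placing that factorization in the middle of a monad whose other terms come from Ulrich bundles. The outcome is our second result.

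\begin{mainthm}\label{main2}
Let $X$ be as above and let $\alpha\in\rH^4(X,\ZZ)$ be algebraic. There is a torsion-free sheaf $\widetilde\sE$ on $\tY$ whose third Chern character represents $\alpha$, up to classes of cycles restricted from the quadric, and such that:
\[
\dim\Ext^2_{\tY}(\widetilde\sE,\widetilde\sE)\le 8=h^{3,1}(X).
\]
\end{mainthm}

The word ``represents'' is made precise in Lemma \ref{gamma}. On a dense subset of every Hodge locus these sheaves are semiregular in the sense of Buchweitz and Flenner \cite{BF03}, so integral algebraicity spreads along the locus.

It remains to find one such point of each Hodge locus at which the given class is algebraic. A fixed multiple $n$ of every Hodge class is algebraic, so it is enough to work modulo $n$. We use Green's density criterion \cite[\S 5]{CHM88}, applied inside Hodge loci, and then monodromy. The use of this criterion to reach all integral classes, or all residue classes, follows Voisin \cite{Voi06} and Benoist \cite{Ben18}.

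The argument says little about the surfaces that represent a given class. On a cubic fourfold, rational surfaces suffice \cite{MO20}. We have no answer to the following.

\begin{question}
Is the group of integral Hodge classes in $\rH^4(X,\ZZ)$ generated by linear sections and surfaces swept out by lines or conics?
\end{question}

The paper is organized as follows. Section \ref{section:background} fixes notation and collects what we need on matrix factorizations and twisted cubics. In Section \ref{section:monad} we attach a monad to a surface in $X$. In Section \ref{section:obstructions} we remove its non-scalar Higgs fields, prove Theorem \ref{main2} and deform the resulting sheaf. Theorem \ref{main1} is proved in Section \ref{section:density}.

\section{Background}\label{section:background}

We work over $\CC$. In a triangulated category, $\fib(u)$ is the cone of $u$ shifted by $[-1]$, and $\Hom^i(E,F)=\Hom(E,F[i])$. A morphism and its twists and shifts are denoted by the same letter.

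\subsection{The fourfold and its cubic sixfold}

Let $X=\{q=c=0\}\subset\PP^6$ be smooth of dimension $4$, where $q$ and $c$ are forms of degrees $2$ and $3$ in $x_1,\dots,x_7$. Let $h$ be the hyperplane class. By the Lefschetz theorems, $\rH^2(X,\ZZ)=\ZZ h$ and $\rH^4(X,\ZZ)/\ZZ h^2$ is torsion-free. We have $h^{4,0}=0$ and $h^{3,1}=8$.

The quadric $Q=\{q=0\}$ is smooth along $X$, so $q$ has rank $7$ or $6$. Let $\Lambda_Q\subset\rH^4(X,\ZZ)$ be the image of $\mathrm{CH}^2(Q_{\mathrm{reg}})$. It is $\ZZ h^2$ in rank $7$. In rank $6$ it is generated by the surfaces cut on $X$ by the two families of $3$-spaces in $Q$. So in a family where the rank of $q$ is constant, the groups $\Lambda_Q$ form a local system of algebraic classes.

Let $V=\CC^8$, let $\PP=\PP^7$ be the space of lines in $V$, and put:
\[
S=\CC[x_0,\dots,x_7],\qquad f=x_0q+c,\qquad R=S/(f),\qquad Y=\{f=0\}\subset\PP.
\]
We have $\omega_Y=\sO_Y(-5)$. The only singular point of $Y$ is $p=(1:0:\dots:0)$. It has type $A_1$ or $A_2$, according to the rank of $q$. Set $Y^\circ=Y\setminus\{p\}$.

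Let $\pi:\tY\to Y$ be the blow-up of $p$ and let $H$ be the pull-back of the hyperplane class. Projection from $p$ identifies $\tY$ with the blow-up of $\PP^6$ along $X$. We write $j:D\to\tY$ for the exceptional divisor of this second blow-up and $\rho:D\to X$ for its ruling. The fibre $\pi^{-1}(p)$ is the strict transform of $Q$, which we identify with $Q$. It meets $D$ along a section of $\rho$, and:
\[
\sO_{\tY}(Q)|_Q\simeq\sO_Q(-1),\qquad \omega_{\tY}|_Q\simeq\sO_Q(-4).
\]
For $\sF\in K_0(\tY)$, let $\gamma(\sF)$ be the class of $c_2(\rho_*j^*\sF)$ in $\rH^4(X,\ZZ)/\ZZ h^2$, where both functors are derived.

\begin{lem}\label{gamma}
The map $\gamma$ is additive and its values are classes of integral cycles. The difference $\ch(\sF)-j_*\rho^*\gamma(\sF)$ is a rational polynomial in $h$ and $D$. Moreover:
\begin{enumerate}[label=\roman*)]
\item $\gamma(\sF)=0$ if $\ch(\sF)\in\QQ[H]$;
\item $\gamma(\sO_{\rho^{-1}\Sigma}(mH))=[\Sigma]$ for every surface $\Sigma\subset X$ and every $m\in\ZZ$;
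\item $\gamma(\sF)\in\Lambda_Q/\ZZ h^2$ if $\sF$ is supported on $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Additivity holds since first Chern classes on $X$ lie in $\ZZ h$. Modulo polynomials in $h$ and $D$, the rational cohomology of $\tY$ is $j_*\rho^*(\rH^4(X,\QQ)/\QQ h^2)$. By Riemann--Roch, $\gamma(\sF)=-\rho_*j^*\ch_3(\sF)$ modulo $\QQ h^2$. Since $\rho_*j^*j_*\rho^*=-\mathrm{id}$, we get the formula for $\ch(\sF)$, and i) and ii) follow. In iii), $\rho_*j^*\sF$ is the restriction to $X$ of a class in $K_0(Q_{\mathrm{reg}})$.
\end{proof}

\subsection{Matrix factorizations and weights}

Let $\MF$ be the quotient of $\rD^b(\operatorname{gr}R)$ by the bounded complexes of free modules. By \cite{Eis80,Buc21} this is the homotopy category of graded matrix factorizations of $f$. An object $E$ has a minimal complete resolution $\cC(E)$, which is a doubly infinite acyclic complex of graded free $R$-modules. There is a natural isomorphism $E(3)\simeq E[2]$, and for every graded module $N$:
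\begin{equation}\label{tate}
\Hom^i(E,N)=\rH^i\big(\Hom_R(\cC(E),N)_0\big).
\end{equation}
We call an element of $\Hom(E,E(1))$ a \emph{Higgs field}. It is \emph{scalar} if it is multiplication by a linear form.

To a summand $R(-j)$ of $\cC(E)$ in homological degree $i$ we assign the \emph{weight} $w=3i-2j$. By periodicity the space
\[
W_w(E)=(\cC(E)_i\otimes_R\CC)_j
\]
depends only on $w$. The \emph{weights of $E$} are the finitely many $w$ with $W_w(E)\neq0$. The shift $[1]$ raises weights by $3$ and the twist $(1)$ raises them by $2$. A triangle $E'\to E\to E''$ gives exact sequences:
\begin{equation}\label{les}
W_{w+3}(E)\to W_{w+3}(E'')\to W_w(E')\to W_w(E)\to W_w(E'').
\end{equation}
Put $E^*=\RHom_R(E,R)(2)$. Then $W_w(E^*)=W_{1-w}(E)^\vee$.

We call a graded $R$-module \emph{linear} if it is generated in degree $0$ and has a linear free resolution over $S$.

\begin{lem}\label{linear}
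If $N$ is linear, then $W_w(N)\simeq\Tor^S_w(N,\CC)\subset\wedge^wV^\vee\otimes N_0$, naturally in $N$. If moreover $N=\bigoplus_{j\ge0}\rH^0(\sN(j))$ for a sheaf $\sN$, this space is $\rH^0(\sN\otimes\Omega^w_\PP(w))$.
\end{lem}

\begin{proof}
Consider the change of rings sequence:
\[
\cdots\to\Tor^S_i(N,\CC)_j\to\Tor^R_i(N,\CC)_j\to\Tor^R_{i-2}(N,\CC)_{j-3}\to\Tor^S_{i-1}(N,\CC)_j\to\cdots
\]
For degree reasons, the first map shown is bijective if $j=i$, and the second if $j>i$. Hence $\Tor^S_w(N,\CC)\simeq\Tor^R_{w+2s}(N,\CC)_{w+3s}$ for all $s\ge0$, and the latter is $W_w(N)$ for $s\gg0$. The rest is the Koszul description of $\Tor^S_w$.
\end{proof}

A \emph{family} of objects over a variety $\Delta$ is a graded matrix factorization of $f$ over $S\otimes\sO_\Delta$. A flat family of finitely generated graded $R$-modules gives such a family locally on $\Delta$, by passing to a high syzygy. A property of objects is \emph{open} if it defines a Zariski-open subset in every family.

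The groups $\Hom^i$ between the fibres of two families are computed by a complex of vector bundles on $\Delta$. This gives the following facts, for a point $t\in\Delta$.
\begin{enumerate}[label=(F\arabic*)]
\item The vanishing of a given $\Hom^i$ is open. So is the condition that all weights are non-negative.
\item If $\Hom^{i+1}$ vanishes at $t$, every element of $\Hom^i$ at $t$ extends to a morphism of families near $t$.
\item If $\Hom^{i-1}$ vanishes at $t$, a morphism of families that is non-zero in $\Hom^i$ at $t$ is non-zero near $t$.
\end{enumerate}

\subsection{Orlov's functor and Serre duality}

The summands $R(-j)$ with $j<0$ form a subcomplex $\cC(E)^{<0}$ of $\cC(E)$. Let $\Phi E$ be the complex of sheaves on $Y$ associated with $\cC(E)/\cC(E)^{<0}$. We use Orlov's theorem in the following form.

\begin{thm}[\cite{Orl09}, see also \cite{BuS15}]\label{orlov}
The functor $\Phi:\MF\to\rD^b(Y)$ is exact and fully faithful, and $\RHom_Y(\Phi E,\sO_Y(-e))=0$ for $0\le e\le4$. Suppose that $N\in\rD^b(\operatorname{gr}R)$ has its cohomology in internal degrees $\ge0$, and $\RHom_R(N,R)$ in internal degrees $\ge1$. Then $\Phi N$ is the complex of sheaves associated with $N$.
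\end{thm}

For an arbitrary $N$, the complex $\Phi N$ differs from the one associated with $N$ by finitely many line bundles $\sO_Y(j)$. For a complex $\sF$ and a scheme point $y\in Y$, we write $\depth_y\sF$ for the least $i$ with $\rH^i_y(\sF_y)\ne0$.

\begin{lem}\label{amplitude}
If the weights of $E$ are $\ge-2$, then $\Phi E\in\rD^{\le0}(Y)$. If they are $\le1$, then $\Phi E\in \rD^{\ge 0}(Y)$ and $\depth_y\Phi E\ge\dim\sO_{Y,y}$ for all $y$. If both conditions hold and $\Phi E$ is perfect, then $\Phi E$ is a vector bundle.
\end{lem}

\begin{proof}
If $3i-2j\ge-2$ and $j\ge0$, then $i\ge0$, which gives the first statement. If $3i-2j\le1$ and $j<0$, then $i\le-1$. As $\cC(E)$ is acyclic, $\Phi E$ is also associated with $\cC(E)^{<0}[1]$. In the second case this is a complex of vector bundles in cohomological degrees $\ge0$, and $Y$ is Cohen--Macaulay. The last statement is the Auslander--Buchsbaum formula.
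\end{proof}

The next lemma is the fractional Calabi--Yau property of \cite{Kuz19}, in a form that allows for the singular point.

\begin{lem}\label{serre}
For $E,F\in\MF$ there is a natural isomorphism:
\[
\Ext^4_Y(\Phi E,\Phi F\otimes\omega_Y)\simeq\Hom(E,F(1)).
\]
If $\Phi E$ is perfect, then $\Hom^i(E,F)^\vee\simeq\Hom^{2-i}(F,E(1))$, naturally in $E$ and $F$.
\end{lem}

\begin{proof}
There is a natural surjection of complexes $\Phi(F(-5))\to(\Phi F)(-5)$. Its kernel is a bounded complex of sums of $\sO_Y,\dots,\sO_Y(-4)$. By Theorem \ref{orlov} the left-hand side is therefore $\Hom(E,F(-5)[4])=\Hom(E,F(1))$. The second statement follows by Serre duality on $Y$.
\end{proof}

\subsection{Points}

For a closed point $x\in Y^\circ$, let $L_x=S/I_x\simeq\CC[t]$ be its coordinate ring, and put $P_x=L_x[-1]$. The module $L_x$ is linear, with $W_w(L_x)=\wedge^w(V/x)^\vee$, and $\Phi L_x$ is perfect. Since $\RHom_R(L_x,R)\simeq L_x(4)[-6]$, we have $L_x^*\simeq L_x[-2]$.

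The space $\Hom_R(R(-j),L_x)_0$ has dimension $1$ for $j\ge0$ and is zero otherwise. So \eqref{tate} gives, naturally in $E$:
\begin{equation}\label{fibre}
\Hom^i(E,L_x)\simeq\Ext^i_Y(\Phi E,\sO_x).
\end{equation}
We say that $E$ is \emph{free at $x$} if $\Phi E$ and $\Phi(E(-1))$ are vector bundles near $x$, placed in degree $0$. In that case \eqref{fibre} and Lemma \ref{serre} give, for all $i\ne1$:
\begin{equation}\label{natural}
\Hom^i(E,P_x)=\Hom^i(E,P_x(1))=\Hom^i(P_x,E)=\Hom^i(P_x,E(1))=0.
\end{equation}

A Higgs field $\psi$ on $L_x$ induces a map $W_2(\psi):W_2(L_x)\to W_0(L_x)$. We regard it as an element of $\wedge^2(V/x)$.

\begin{lem}\label{pointhiggs}
The contraction of $W_2(\psi)$ with $df_x\in(V/x)^\vee$ is zero. If $W_2(\psi)=0$, then $\psi$ is scalar.
\end{lem}

\begin{proof}
The complete resolution of $L_x$ comes from the Koszul matrix factorization:
\[
\cC(L_x)_i=\bigoplus_{s\in\ZZ}\wedge^{i-2s}(V/x)^\vee\otimes R(-i-s).
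\]
Modulo $I_x$, its differential is the wedge product with $t^2df_x$. Apply \eqref{tate} with $N=L_x(1)$. There are no cochains of degree $-1$. A cochain of degree $0$ is a pair $(\lambda t,\omega)$ with $\lambda\in\CC$ and $\omega\in\wedge^2(V/x)$. It is a cocycle exactly when $\omega$ kills $df_x$. Finally $\omega=W_2(\psi)$, and the pairs $(\lambda t,0)$ are the scalars.
\end{proof}

\subsection{Twisted cubics and Ulrich bundles on cubic fourfolds}

A sheaf on a projective space is \emph{Ulrich} if its module of twisted global sections is Cohen--Macaulay, is generated in degree $0$ and has a linear resolution.

Let $Z$ be a smooth cubic fourfold containing no plane. By \cite[Theorem A]{LLSS17}, the Hilbert scheme $M_3(Z)$ of generalized twisted cubics on $Z$ is smooth and irreducible. The span of a curve $C\in M_3(Z)$ cuts out an integral cubic surface $Z_C\subset Z$. If $C$ is arithmetically Cohen--Macaulay, then $\sI_{C/Z_C}(2)$ is Ulrich, and we put:
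\[
\sK_C=\ker\big(\sO_Z^3\to\sI_{C/Z_C}(2)\big).
\]

We also need the other curves of $M_3(Z)$. Given $x\in Z$, choose a $3$-space through $x$ in the tangent hyperplane at $x$, and a non-zero linear form $\ell$ on it that vanishes at $x$. On the corresponding cubic surface, the ideal $\ell\cdot\sI_x$ defines a curve $C_0\in M_3(Z)$ with an embedded point at $x$, see \cite[\S 1]{LLSS17}. It satisfies:
\begin{equation}\label{nonCM}
\sI_{C_0/Z_{C_0}}(1)\simeq\sI_{x/Z_{C_0}}.
\end{equation}

\begin{thm}[{\cite[\S 2.2 and \S 3]{FK22}}]\label{FK}
There are twisted cubics $C_1,C_2\subset Z$ with $\Ext^2_Z(\sK_{C_2},\sK_{C_1})=0$, and an extension
\[
0\to\sK_{C_1}\to\sF_0\to\sK_{C_2}\to0,
\]
such that $\sF_0$ is a smooth point of the moduli space of simple sheaves on $Z$. For a general deformation $\sF$ of $\sF_0$, the sheaf $\sF(1)$ is an Ulrich bundle of rank $6$. Its Chern character is a polynomial in the hyperplane class.
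\end{thm}

\section{A monad attached to a surface}\label{section:monad}

Call a class in the Grothendieck group of coherent sheaves on $Y$ \emph{constant} if it is the class of a perfect complex $\sF$ with $\ch(\pi^*\sF)\in\QQ[H]$. Such classes do not affect $\gamma$, so we may add them freely. In this section we use that freedom to represent any subvariety by an object whose Higgs fields are visible at general points.

\subsection{Steiner modules}

The cubic $Y$ is a hyperplane section of a smooth cubic sevenfold, which carries an Ulrich bundle by \cite{BH89}. Let $\sU$ be the restriction of this bundle to $Y$, and let $r$ be its rank. Then $\sU$ is a vector bundle with $\det\sU\simeq\sO_Y(r)$, and it is the cokernel of a $3r\times3r$ matrix $\Theta$ of linear forms. All twists of $\sU$ and $\sU^\vee$ have constant class, because the even rational cohomology of the sevenfold is generated by the hyperplane class.

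Let $U$ be the module of twisted global sections of $\sU$. By Theorem \ref{orlov}, $\Phi U=\sU$ and $\Phi(U(-1))=\sU(-1)$. The same holds for $U^*$, which is the module of the Ulrich bundle $\sU^\vee(2)$. Using the Euler sequence, define:
\[
A=\coker\big(U(-1)\to U\otimes V\big),\qquad B=A^*.
\]
The module $A$ is linear of projective dimension $2$ over $S$, and it is the module of sections of $\sA=\sU\otimes\sT_\PP(-1)$. So the weights of $A$ lie in $[0,2]$ and those of $B$ in $[-1,1]$.

The defining triangle of $A$ and its dual give $\Phi A=\sA$ and $\Phi(B(-1))=\sU^\vee(2)\otimes\Omega_\PP$. By Lemma \ref{amplitude}, $\Phi(A(-1))$ and $\Phi B$ are vector bundles too. Thus $A$ and $B$ are free at every point, and $\Phi A$ and $\Phi B$ have constant class.

\begin{lem}\label{steiner}
Let $\Gamma\ne\{p\}$ be a subvariety of $Y$ and put $N=\bigoplus_{j\ge0}\rH^0(\sO_\Gamma(m+j))$ with $m\gg0$. Then $N$ is linear with weights in $[0,7]$, and for $k\gg0$ there are:
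\begin{enumerate}[label=\roman*)]
\item a morphism $A^k\to N$ which is surjective on $W_0$, $W_1$, $W_2$;
\item a morphism $N\to B^k[2]$ which is injective on $W_5$, $W_6$, $W_7$.
\end{enumerate}
For $N=L_x$ one may take $k=29$.
\end{lem}

\begin{proof}
Linearity follows from Castelnuovo--Mumford regularity, and the bound on weights from Lemma \ref{linear}. By the same lemma, evaluation of sections gives maps of vector bundles on $Y$:
\[
\mu_w:\sA^\vee\otimes W_w(A)\to\Omega^w_\PP(w)|_Y.
\]
We show that $\mu_w$ is surjective for $w\le2$. For $w=0$ this holds because $\sA$ is globally generated.

Consider first the analogous map $\sU^\vee\otimes W_1(U)\to\Omega_\PP(1)|_Y$. The space $W_1(U)$ is spanned by the columns of $\Theta$. If the map is not surjective at $x$, there is a point $v\neq x$ of $\PP$ with $\im\Theta(v)\subset\im\Theta(x)$. Then the line through $x$ and $v$ lies in $Y$ and $\sU$ is trivial on it. This contradicts $\det\sU\simeq\sO_Y(r)$.

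Now multiply sections of $\sU\otimes\Omega_\PP(1)$ by sections of $\sT_\PP(-1)$. This shows that $\mu_1$ is surjective. Taking instead their wedge product with the identity section of $\sT_\PP(-1)\otimes\Omega_\PP(1)$ shows that $\mu_2$ is surjective.

Tensor $\mu_w$ with $\sO_\Gamma(m)$ and take global sections. For $m\gg0$ and $w\le2$, we find that $\Hom_R(A,N)_0\otimes W_w(A)\to W_w(N)$ is surjective. This proves i). For $N=L_x$ it is enough to use $1+7+21=29$ copies of $A$.

Dualizing $A^{29}\to L_x$ gives a morphism $L_x[-2]\to B^{29}$ which is injective on $W_1$, $W_0$, $W_{-1}$. This is ii) for $L_x$. In general, evaluation at finitely many points $x_i\in\Gamma\cap Y^\circ$ gives a map $N\to\bigoplus L_{x_i}$ which is injective in degree $0$. By Lemma \ref{linear} it is injective on every $W_w$, and ii) follows.
\end{proof}

By \eqref{les}, the fibre of a morphism as in i) has non-negative weights.

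\subsection{Test objects}

A general section $Z$ of $Y$ by a $5$-space is a smooth cubic fourfold not containing $p$. It contains no plane, by the Noether--Lefschetz argument applied to a smooth hyperplane section of $Y$.

\begin{defn}
Let $Z\subset Y$ be a smooth linear section of dimension $4$. Let $\sG$ be an Ulrich bundle of rank $6$ on $Z$ whose Chern character is a polynomial in the hyperplane class, and let $G$ be its module. We call $T=G(1)[-1]$ a \emph{test object} with support $Z$.
\end{defn}

\begin{lem}\label{testsheaf}
A test object $T$ has weights in $[-1,2]$. We have $\Phi T=\ker(\sO_Y(1)^{18}\to\sG(1))$, and there is a triangle:
\[
\sO_Y^{18}\to\Phi(T(-1))\to\sG[-1].
\]
In particular, $T$ is free at every point of $Y^\circ\setminus Z$. The sheaf $\Phi T$ has constant class, is locally free outside $Z$, and has depth $\dim\sO_{Y,y}-1$ at each $y\in Z$.
\end{lem}

\begin{proof}
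The module $G$ is linear of projective dimension $3$ over $S$, which gives the weights. We have $\RHom_R(G,R)=G'[-2]$, where $G'$ is the module of the Ulrich bundle $\sG^\vee(2)$. Both $G$ and $G'$ have $18$ generators in degree $0$. Therefore $\ker(R(1)^{18}\to G(1))$ and the fibre of the universal map $G\to R^{18}[2]$ satisfy the degree conditions of Theorem \ref{orlov}. They represent $T$ and $G=T(-1)[1]$, respectively.
\end{proof}

The next proposition lets us check properties of test objects on points.

\begin{prop}\label{test}
Suppose that an open property holds for $P_x\oplus P_x$, for all $x$ in a dense open subset of $Y^\circ$. Then it holds for some test object. The support of this object can be chosen different from finitely many given ones.
\end{prop}

\begin{proof}
Choose $x$ in this open subset, outside the given supports, and lying on a smooth section $Z$ with no planes. For $C\in M_3(Z)$ and for a sheaf $\sF$ on $Z$, put:
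\[
N_C=\bigoplus_{j\ge1}\rH^0(\sI_{C/Z_C}(1+j)),\qquad T(\sF)=\Big(\bigoplus_{j\ge0}\rH^0(\sF(j))\Big)(2)[-1].
\]
The coordinate rings of $Z$ and $Z_C$ have finite projective dimension over $R$, so they vanish in $\MF$. Hence $T(\sK_C)\simeq N_C(3)[-2]\simeq N_C$. By \eqref{nonCM}, we also have $N_{C_0}\simeq P_x$.

The sheaves $\sI_{x/Z_{C_0}}(j)$ have no higher cohomology for $j\ge1$, so the modules $N_C$ form a flat family near $C_0$. Since $M_3(Z)$ is irreducible, the property holds for $T(\sK_C\oplus\sK_{C'})$ when $(C,C')$ is general.

Let $\Delta$ be a smooth irreducible \'etale neighbourhood of $\sF_0$ in the moduli space of simple sheaves, carrying a universal family. The sheaves $\sK_C(j)$ have no higher cohomology for $j\ge0$. So, after shrinking $\Delta$, the objects $T(\sF)$ form a family over $\Delta$.

By the vanishing of $\Ext^2$ in Theorem \ref{FK}, the extension $\sF_0$ deforms with the pair $(C_1,C_2)$. Thus for general $(C,C')$, some extension $\sF$ of $\sK_{C'}$ by $\sK_C$ belongs to $\Delta$. Scaling the extension class degenerates $T(\sF)$ to $T(\sK_C\oplus\sK_{C'})$, so $T(\sF)$ has the property. Hence it holds at a general point of $\Delta$, where $T(\sF)$ is a test object by Theorem \ref{FK}.
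\end{proof}

As a first application, we factor obstruction classes through test objects.

\begin{lem}\label{factor}
Let $A'=A_1\oplus A_2$, where $A_1$ is a sum of copies of $A$ and $A_2=A^{58}$. Let $B'$ be a sum of copies of $B$. Every element of $\Hom^2(A',B')$ is a finite sum of compositions
\[
A'\xrightarrow{a_i}T_i[1]\xrightarrow{b_i}B'[2],
\]
where the $T_i$ are test objects with distinct supports and each $\fib(a_i|_{A_2})$ has non-negative weights.
\end{lem}

\begin{proof}
Let $\lambda$ be a non-zero linear form on $\Hom^2(A',B')$. It is enough to find one such composition, with a new support, on which $\lambda$ does not vanish. Consider the following property of an object $T$: we have $\Hom^2(A',T)=\Hom^2(T,B')=0$, and there are $a:A'\to T[1]$ and $b:T[1]\to B'[2]$ such that $\lambda(ba)\ne0$ and $\fib(a|_{A_2})$ has non-negative weights. It is open by (F1) and (F2). By Proposition \ref{test}, we need only check it for $T[1]=L_x^2$ with $x$ general.

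The vanishing is given by \eqref{natural}. The condition on weights holds for general $a$, by Lemma \ref{steiner}. By Lemma \ref{serre}, $\lambda$ corresponds to a non-zero morphism $\psi:B'\to A'(1)$, and $\lambda(ba)$ is the Serre pairing of $b$ with $a\psi$. The map of vector bundles $\Phi(B'(-1))\to\Phi A'$ induced by $\psi$ is non-zero, so it is non-zero at a general point $x$. By \eqref{fibre}, $a\psi\ne0$ for general $a$. Hence $\lambda(ba)\neq0$ for some $b$.
\end{proof}

\subsection{The monad}

\begin{defn}
An object $M\in\MF$ is \emph{admissible} if:
\begin{enumerate}[label=\roman*)]
\item $\Phi M$ is a torsion-free sheaf which is Cohen--Macaulay at $p$ and has depth $\ge2$ at all points of codimension $\ge3$;
\item $\Phi(M(-1))$ has cohomology sheaves only in degrees $0$ and $1$, and the one in degree $1$ is supported in codimension $\ge3$.
\end{enumerate}
\end{defn}

The objects $U$ and $A$ are admissible, and so are direct sums of admissible objects. An admissible object is free at a general point.

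\begin{lem}\label{detect}
Let $\varphi$ be a Higgs field on an admissible object $M$. Suppose that $a\varphi=0$ for all $a\in\Hom(M,L_x)$ and all $x$ in a Zariski-dense subset of $Y^\circ$. Then $\varphi=0$.
\end{lem}

\begin{proof}
Put $\sM=\Phi M$ and let $\sH^0,\sH^1$ be the cohomology sheaves of $\Phi(M(-1))$. The depth condition gives $\Ext^1_Y(\sH^1,\sM)=0$. So $\Hom(M,M(1))$ injects into $\Hom_Y(\sH^0,\sM)$. By \eqref{fibre}, the image of $\varphi$ vanishes at a dense set of points. It is zero because $\sM$ is torsion-free.
\end{proof}

\begin{prop}\label{monad}
Let $\Gamma_1,\dots,\Gamma_s$ be subvarieties of $Y$ other than $\{p\}$, not necessarily distinct. For $m\gg0$ there is an admissible object $M$ such that $[\Phi M]+\sum_k[\sO_{\Gamma_k}(m)]$ is constant.
\end{prop}

\begin{proof}
Let $N$ be the direct sum of the modules attached to the $\Gamma_k$ in Lemma \ref{steiner}. That lemma gives morphisms $u_1:A_1\to N$ and $v:N\to B'[2]$, where $A_1$ and $B'$ are sums of copies of $A$ and $B$. By \eqref{les}:
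\[
K_1=\fib(u_1)\ \text{has weights}\ \ge0,\qquad F=\fib(v)[-1]\ \text{has weights}\ \le1.
\]
Put $A_2=A^{58}$, $A'=A_1\oplus A_2$ and $u=(u_1,0):A'\to N$.

We would like to take the cohomology of $A'\to N\to B'[2]$, but $vu$ may be non-zero. So write $vu=\sum b_ia_i$ as in Lemma \ref{factor}. Let $Z_i$ be the support of $T_i$ and $\sG_i$ its Ulrich bundle. Put:
\[
T=\bigoplus T_i,\qquad a=(a_i):A'\to T[1],\qquad A''=\fib(a).
\]
The composition $u'':A''\to A'\to N$ satisfies $vu''=0$, so it lifts to a morphism $A''\to F[1]$. Let $M$ be the fibre of this lift, and let $K=\fib(u'')$. By the octahedral axiom we have triangles:
\begin{align}
&F\to M\to A'', && T\to A''\to A',\label{upper}\\
&B'\to M\to K, && T\to K\to K_1\oplus A_2.\label{lower}
\end{align}
The connecting morphism of the last triangle restricts to $a|_{A_2}$ on $A_2$. The statement on the class of $\Phi M$ follows, as $\Phi A$, $\Phi B$ and $\Phi T$ have constant class.

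By \eqref{lower} the weights of $M$ are $\ge-1$, so $\Phi M\in\rD^{\le0}(Y)$. Apply Lemmas \ref{amplitude} and \ref{testsheaf} to \eqref{upper}. We find that $\depth_y\Phi M\ge\dim\sO_{Y,y}$ outside $\bigcup Z_i$, and that $\depth_y\Phi M\ge\dim\sO_{Y,y}-1$ on $\bigcup Z_i$. This union has codimension $2$ and avoids $p$, so condition i) holds.

By \eqref{upper} the weights of $M(-1)$ are $\le0$, so $\Phi(M(-1))\in\rD^{\ge0}(Y)$. Now twist \eqref{lower} by $(-1)$ and apply $\Phi$. The objects $B'(-1)$ and $A_2(-1)$ give vector bundles, and $K_1(-1)$ gives an object of $\rD^{\le0}(Y)$. Hence $\Phi(M(-1))$ has no cohomology in degrees $\ge2$, and its cohomology in degree $1$ is a quotient of:
\[
\coker\Big(\Phi(A_2(-1))\to\bigoplus\sG_i\Big).
\]
Each component $\Phi(A_2(-1))\to\sG_i$ is surjective, by Lemma \ref{amplitude} applied to $\fib(a_i|_{A_2})(-1)$. So the cokernel is supported on the intersections $Z_i\cap Z_j$ with $i\ne j$. These have codimension $\ge3$, which proves ii).
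\end{proof}

\section{Removing the obstructions}\label{section:obstructions}

We now modify an admissible object so that only scalar Higgs fields remain. Then we transfer the result to the smooth variety $\tY$, where the semiregularity theorem applies.

\subsection{Elementary modification along test objects}

\begin{prop}\label{kill}
Let $M$ be admissible. There is a morphism $e:E\to M$ in $\MF$ such that:
\begin{enumerate}[label=\roman*)]
\item every Higgs field on $E$ is scalar;
\item $\Phi E$ is a torsion-free sheaf, Cohen--Macaulay at $p$, and $[\Phi E]-[\Phi M]$ is constant;
\item the map $\Hom(M,M(1))\to\Hom(E,M(1))$ induced by $e$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
It is enough to prove this for $M\oplus U\oplus A^{116}$. So we assume that $U\oplus A^{116}$ is a direct summand of $M$.

\begin{claim}\label{separating}
Let $x\in Y^\circ$ and $k\le4$. For general $a\in\Hom(M,L_x^k)$, the map $\psi\mapsto\psi a$ is injective on $\Hom(L_x^k,L_x(1))$.
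\end{claim}

\begin{proof}
Let $K$ be the fibre of the restriction of $a$ to $A^{116}$. By Lemma \ref{steiner} it has non-negative weights, so $\Phi(K(-1))\in\rD^{\le0}(Y)$. If $\psi a=0$, then $\psi$ comes from $\Hom^{-1}(K,L_x(1))$. This group is zero by \eqref{fibre}.
\end{proof}

Call $a$ \emph{separating} if it has the property of Claim \ref{separating}.

\begin{claim}\label{nonscalar}
Let $\varphi$ be a non-scalar Higgs field on $M$. For general $x$, there is a separating $a\in\Hom(M,L_x^2)$ such that $a\varphi\neq\psi a$ for every Higgs field $\psi$ on $L_x^2$.
\end{claim}

\begin{proof}
Suppose this fails for all $x$ in a Zariski-dense subset $\Xi\subset Y^\circ$. For $x\in\Xi$ and $a$ separating, write $a\varphi=\psi_aa$. For a general pair $(a,a')$ we get:
\[
(\psi_{a+a'}-\psi_a)a+(\psi_{a+a'}-\psi_{a'})a'=0.
\]
So $\psi_a=\psi_{a'}$, by Claim \ref{separating} with $k=4$. By linearity, a single $\psi$ then works for all $a\in\Hom(M,L_x^2)$. Its first diagonal entry is a Higgs field $\psi_x$ on $L_x$ such that:
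\begin{equation}\label{pointwise}
a\varphi=\psi_xa\qquad\text{for all }a\in\Hom(M,L_x).
\end{equation}

We first show that $\psi_x$ is scalar. Let $\varphi_A$ be the diagonal block of $\varphi$ on one copy of $A$. Applying $W_2$ to \eqref{pointwise} gives, for all $a:A\to L_x$:
\[
W_0(a)\circ W_2(\varphi_A)=W_2(\psi_x)\circ W_2(a).
\]
In the notation of the proof of Lemma \ref{steiner}, the bundle map $\mu_0\circ(1\otimes W_2(\varphi_A))$ thus vanishes on $\ker\mu_2$ over $\Xi$, hence everywhere. As $\mu_2$ is surjective, we obtain an element
\[
\omega\in\Hom_Y(\Omega^2_\PP(2)|_Y,\sO_Y)=\wedge^2V
\]
whose value at each $x\in\Xi$ is $W_2(\psi_x)$.

View $\omega$ as a map $V^\vee\to V$. By Lemma \ref{pointhiggs}, $\omega(df_x)$ is proportional to $x$ for all $x\in \Xi$. So there is a linear form $\ell$ with $\omega(df_x)=\ell(x)x$ on $Y$. Both sides are quadratic, so the identity holds on $V$. If $\ell\neq0$, then $\omega$ is invertible and $df$ vanishes on a hyperplane, which is absurd. Hence $\omega\circ df=0$. The partial derivatives of $f$ are linearly independent, since $Y$ is not a cone, so $\omega=0$. By Lemma \ref{pointhiggs}, $\psi_x$ is scalar for every $x\in\Xi$.

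The diagonal block of $\varphi$ on $U$ is a bundle map $\sU(-1)\to\sU$. By \eqref{pointwise} it is scalar at the points of $\Xi$, so it is multiplication by a linear form $\ell'$. Then $\psi_x$ is multiplication by $\ell'$ for all $x\in\Xi$. Lemma \ref{detect} gives $\varphi=\ell'$, a contradiction.
\end{proof}

We now construct test objects $T_1,T_2,\dots$ and morphisms $a_i:M\to T_i[1]$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\Hom^2(M,T_i)$, $\Hom(M,T_i(1))$, $\Hom(T_i,M(1))$ and $\Hom^{-1}(T_i,M(1))$ vanish;
\item $\Hom(T_i,T_j(1))=0$ for $i\ne j$;
\item the map $\psi\mapsto\psi a_i$ is injective on $\Hom(T_i,T_i(1))$.
\end{enumerate}
Suppose that $k\ge0$ of them have been chosen. Let $\mathfrak h_k$ be the space of Higgs fields $\varphi$ on $M$ such that $a_i\varphi\in\Hom(T_i,T_i(1))\,a_i$ for all $i\le k$. Assume that $\mathfrak h_k$ contains a non-scalar $\varphi$.

For an object $T$ and a morphism $a:M\to T[1]$ with fibre $K$, there is an exact sequence:
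\begin{multline*}
\Hom(M,T(1))\to\Hom(K,T(1))\to\Hom(T,T(1))\\
\xrightarrow{\psi\mapsto\psi a}\Hom^1(M,T(1))\to\Hom^1(K,T(1)).
\end{multline*}
Consider the following property of $T$: conditions (a) and (b) hold with $T_{k+1}=T$, and there is an $a$ such that $\Hom(K,T(1))=0$ and $a\varphi$ has non-zero image in $\Hom^1(K,T(1))$. This property is open by (F1), (F2) and (F3). It holds for $T=P_x\oplus P_x$ with $x$ general, by \eqref{natural} and Claim \ref{nonscalar}, since $M,T_1,\dots,T_k$ are free at $x$. So Proposition \ref{test} provides $T_{k+1}$ and $a_{k+1}$ satisfying (a), (b), (c), with $\varphi\notin\mathfrak h_{k+1}$.

After finitely many steps $\mathfrak h_k$ consists of scalars. Put $T=\bigoplus_{i\le k}T_i$ and $a=(a_i)$, and define $E$ by the triangle:
\[
T\xrightarrow{\iota}E\xrightarrow{e}M\xrightarrow{a}T[1].
\]
Then ii) follows from Lemma \ref{testsheaf}, and iii) from $\Hom^{-1}(T,M(1))=0$.

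Let $\chi$ be a Higgs field on $E$. Since $\Hom(T,M(1))=0$, it extends to a morphism of triangles $(\psi,\chi,\varphi)$, so that $a\varphi=\psi a$. By (b), $\psi$ is diagonal. Hence $\varphi\in\mathfrak h_k$ is scalar, and after subtracting it we may assume $\varphi=0$. Then $\psi=0$ by (c). Thus $e\chi=0$ and $\chi\iota=0$. Write $\chi=\chi'e$ with $\chi':M\to E(1)$. By iii) we have $e\chi'=0$, so $\chi'$ comes from $\Hom(M,T(1))=0$. This proves i).
\end{proof}

\subsection{Lifting to the blow-up}

The sheaf $\Phi E$ need not be locally free at $p$. The next lemma shows that this adds no obstructions on $\tY$.

\begin{lem}\label{lift}
Let $\sE$ be a torsion-free sheaf on $Y$ which is Cohen--Macaulay at $p$. Then $\sE|_{Y^\circ}$ extends to a sheaf $\widetilde\sE$ on $\tY$, locally free near $Q$, for which the following restriction map is injective:
\[
\Ext^4_{\tY}(\widetilde\sE,\widetilde\sE\otimes\omega_{\tY})\to\Ext^4_{Y^\circ}(\sE,\sE\otimes\omega_Y).
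\]
\end{lem}

\begin{proof}
By \cite{Eis80}, near $p$ the sheaf $\sE$ is the sum of a free sheaf and $\coker\phi_1$. Here $(\phi_1,\phi_2)$ is a matrix factorization of $q+c$, of some size $k$, whose entries vanish at $p$. On the blow-up of $\PP$ at $p$, divide each $\phi_i$ by the equation of the exceptional divisor. Since $p$ is a double point, we get a matrix factorization of the equation of $\tY$. Its cokernels are locally free, as $\tY$ is smooth. Using the first cokernel and the free summand, we define $\widetilde\sE$.

The restrictions $\sS_1,\sS_2$ of the two cokernels to $Q$ are presented by a factorization of $q$ into matrices of linear forms. So these bundles and their duals have no intermediate cohomology in any twist, and $\rH^0(\sS_2(-1))=0$. There are exact sequences:
\[
0\to\sS_1(-1)\to\sO_Q^k\to\sS_2\to0,\qquad 0\to\sS_2(-1)\to\sO_Q^k\to\sS_1\to0.
\]
They show that $\rH^3(\sS_1^\vee\otimes\sS_1(-m))$ is a quotient of $\Hom_Q(\sS_1,\sS_2(3-m))$. This is zero for $m\ge4$, because $\sS_1$ is globally generated. Hence $\rH^3(\mathcal End(\widetilde\sE|_Q)(-m))=0$ for $m\ge4$.

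The kernel of the restriction map is a quotient of
\[
\rH^4_Q(\sV)=\varinjlim_l\rH^3(\sV(lQ)/\sV),\qquad\text{where}\quad\sV=\mathcal End(\widetilde\sE)\otimes\omega_{\tY}.
\]
The sheaf $\sV(lQ)/\sV$ is filtered by the bundles $\mathcal End(\widetilde\sE|_Q)(-m)$ with $5\le m\le l+4$. So this group vanishes.
\end{proof}

If $\Phi E$ and $\Phi F$ are sheaves and $\Phi F$ has depth $6$ at $p$, then removing $p$ does not change $\Ext^4$. So Lemma \ref{serre} gives a natural isomorphism:
\begin{equation}\label{punctured}
\Ext^4_{Y^\circ}(\Phi E,\Phi F\otimes\omega_Y)\simeq\Hom(E,F(1)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main2}]
Every surface in $X$ is a component of a complete intersection. So we may write $\alpha\equiv-\sum[\Sigma_k]$ modulo $h^2$, with integral surfaces $\Sigma_k$. Let $M_\alpha$ be the admissible object given by Proposition \ref{monad} for the cones $\Gamma_k=\pi(\rho^{-1}\Sigma_k)$. Put $\sM_\alpha=\Phi M_\alpha$.

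By the localization sequence, $[\widetilde\sM_\alpha]+\sum[\sO_{\rho^{-1}\Sigma_k}(mH)]$ is the sum of the pull-back of a constant class and a class supported on $Q$. Lemma \ref{gamma} then gives:
\begin{equation}\label{class}
\gamma(\widetilde\sM_\alpha)\equiv\alpha\pmod{\Lambda_Q}.
\end{equation}
Apply Proposition \ref{kill} to $M_\alpha$ and put $\sE=\Phi E$. For the same reason, $\gamma(\widetilde\sE)\equiv\alpha$ modulo $\Lambda_Q$. By Serre duality, Lemma \ref{lift} and \eqref{punctured}:
\[
\dim\Ext^2_{\tY}(\widetilde\sE,\widetilde\sE)\le\dim\Hom(E,E(1))\le8.\qedhere
\]
\end{proof}

\subsection{Deforming along Hodge loci}

For a sheaf $\sF$ on $\tY$ with Atiyah class $\At(\sF)$, the relevant component of the semiregularity map is:
\[
\sigma_\sF:\Ext^2_{\tY}(\sF,\sF)\to\rH^4(\Omega^2_{\tY})\simeq\rH^{1,3}(X),\qquad \xi\mapsto\tfrac12\operatorname{Tr}(\xi\cdot\At(\sF)^2).
\]
Up to a non-zero factor, its transpose sends $\eta\in\rH^2(\Omega^4_{\tY})$ to $\eta\cdot\At(\sF)^2\in\Ext^4(\sF,\sF\otimes\omega_{\tY})$. We use two results of Buchweitz and Flenner.

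\begin{thm}[{\cite[\S 4 and proof of Theorem 5.1]{BF03}, see also \cite[\S 4]{Per26}}]\label{BF}
The image of $\sigma_\sF$ contains the contraction of $\ch_3(\sF)$ with every element of $\rH^1(\sT_{\tY})$. Suppose that $\sigma_\sF$ is injective, and that $\ch(\sF)$ stays of Hodge type in a deformation of $\tY$ over a smooth germ. Then $\sF$ extends to a flat family of sheaves over this germ.
\end{thm}

Let $\sP$ be the universal cover of the space of pairs $(q,c)$ that define a smooth fourfold. It is the union of the open stratum $\sP_7$ and the smooth closed stratum $\sP_6$, indexed by the rank of $q$. For $b\in\sP$ we write $X_b$ for the fourfold, and we identify all the lattices $\rH^4(X_b,\ZZ)$ with a fixed lattice $\Lambda$.

For $\mu\in\Lambda_\RR$, let $\NL(\mu)\subset\sP$ be the locus where $\mu$ has type $(2,2)$. It is the zero locus of a holomorphic section of the rank $8$ bundle with fibres $\rH^{1,3}(X_b)$. At $b\in\NL(\mu)$ the derivative of this section is the map $\nabla\mu:\rT_b\sP\to\rH^{1,3}(X_b)$ given by contraction with Kodaira--Spencer classes. We say that $\mu$ is \emph{regular along} a subspace of $\rT_b\sP$ if $\nabla\mu$ is surjective on it. We use the same term for a submanifold through $b$ with that tangent space.

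\begin{prop}\label{variational}
Let $b\in\sP_k$, with $k\in\{6,7\}$. Suppose that $X_b$ carries an algebraic class $\beta\in\Lambda$ which is regular along $\sP_k$. Let $\alpha\in\Lambda$ be algebraic on $X_b$, and let $\Delta\subset\NL(\alpha)\cap\sP_k$ be a complex submanifold through $b$. Then $\alpha$ is algebraic at all points of $\Delta$ near $b$.
\end{prop}

\begin{proof}
Take $X=X_b$. Apply Proposition \ref{kill} to $M=M_\alpha\oplus M_\beta\oplus M_{-\beta}$ and put $\sE=\Phi E$. As above, $\gamma(\widetilde\sE)\equiv\alpha$ modulo $\Lambda_Q$, and $\Ext^2(\widetilde\sE,\widetilde\sE)$ has dimension at most $8$. We show that $\sigma_{\widetilde\sE}$ is surjective, hence injective.

The classes of $\Lambda_Q$ stay algebraic along $\sP_k$. So \eqref{class}, Lemma \ref{gamma} and the first part of Theorem \ref{BF} show that $\sigma_{\widetilde\sM_\beta}$ is surjective.

Now let $\eta\in\rH^2(\Omega^4_{\tY})$ satisfy $\eta\cdot\At(\widetilde\sE)^2=0$. Through \eqref{punctured}, the restriction of $\eta\cdot\At(\widetilde\sM_\beta)^2$ to $Y^\circ$ is a Higgs field on $M_\beta$. Its composition with $E\to M_\beta$ is zero, by functoriality of the Atiyah class on $Y^\circ$. So it is zero, by Proposition \ref{kill} iii). Lemma \ref{lift} gives $\eta\cdot\At(\widetilde\sM_\beta)^2=0$ on $\tY$, and thus $\eta=0$. This proves that $\sigma_{\widetilde\sE}$ is surjective.

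The blow-ups of $\PP^6$ along the $X_t$, for $t\in\Delta$, form a smooth family. By Lemma \ref{gamma}, $\ch(\widetilde\sE)$ stays of Hodge type in it. By Theorem \ref{BF}, $\widetilde\sE$ deforms to sheaves $\widetilde\sE_t$ for $t$ near $b$. The classes $\gamma(\widetilde\sE_t)$ are algebraic and locally constant. They agree with $\alpha$ modulo the algebraic classes $\Lambda_Q$, so $\alpha$ is algebraic on $X_t$.
\end{proof}

\section{Density of Hodge loci and the main theorem}\label{section:density}

To apply Proposition \ref{variational} we need many regular classes along an arbitrary Hodge locus. So we first verify Green's infinitesimal criterion at every point of $\sP$, with room for eight further conditions.

\begin{lem}\label{green}
Let $b\in\sP$ and let $W\subset\rT_b\sP$ be a subspace of codimension at most $8$. The classes that are regular along $W$ form a dense open subset of $\rH^{2,2}(X_b)_\RR$.
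\end{lem}

\begin{proof}
The condition is Zariski-open, so it is enough to find one complex class. A primitive class $\mu$ fails the condition if and only if it is orthogonal to $\nabla\eta(W)$ for some $[\eta]\in\PP(\rH^{3,1})\simeq\PP^7$. Here $\nabla\eta:\rT_b\sP\to\rH^{2,2}_{\mathrm{prim}}$ is the derivative of $\eta$. If all the spaces $\nabla\eta(W)$ have dimension at least $8$, a dimension count produces $\mu$. So it suffices to show that $\nabla\eta$ has rank at least $16$ for every $\eta\ne0$.

We use the Jacobian ring of a complete intersection \cite{Ter90,Kon91}:
\[
\CC[x_1,\dots,x_7,y_1,y_2]\big/\big(q,\ c,\ y_1\partial_iq+y_2\partial_ic\big).
\]
It is bigraded by $\deg x_i=(0,1)$, $\deg y_1=(1,-2)$ and $\deg y_2=(1,-3)$. Its piece of bidegree $(k,-2)$ is $\rH^{4-k,k}_{\mathrm{prim}}$. Up to a non-zero factor, a tangent vector $(\dot q,\dot c)$ acts as multiplication by $y_1\dot q+y_2\dot c$.

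Substituting $(y_1,y_2)=(x_0,1)$ maps this ring to $J=S/(\partial_0f,\dots,\partial_7f)$, and sends $\eta$ to a non-zero linear form $\ell$. The cubics $x_0\dot q+\dot c$ span a subspace of codimension at most $2$ in $J_3$, by the relations $x_0\partial_if=0$ and because $q$ has rank at least $6$. By semicontinuity, $\dim J_4\ge\binom84=70$. Hence:
\[
\operatorname{rank}\nabla\eta\ \ge\ \dim\ell J_3-2\ \ge\ 68-\dim(J/\ell J)_4.
\]
We claim that $\dim(J/\ell J)_4\le50$.

Restrict the partial derivatives of $f$ to the hyperplane $\{\ell=0\}\simeq\PP^6$. If $\ell(p)\ne0$, this system of quadrics has no base points, so $\dim(J/\ell J)_4\le\binom74=35$.

If $\ell(p)=0$, the base scheme has length at most $2$ and is supported at $p$. Six general members of the system generate its ideal at $p$. By Bertini, they cut out the base scheme and a set $\Xi$ of at least $62$ further reduced points. The coordinate ring of this complete intersection has dimension $1+6+15+20+15=57$ in degree $4$. The set $\Xi$ spans $\PP^6$, since a finite intersection of quadrics in $\PP^5$ has at most $32$ points. A seventh general member vanishes at no point of $\Xi$. So its multiples span at least $7$ dimensions in degree $4$ of the coordinate ring. This gives $\dim(J/\ell J)_4\le57-7=50$.
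\end{proof}

Let $\sR$ be the set of pairs $(b,\mu)$ with $\mu\in\rH^{2,2}(X_b)_\RR$ regular along $\sP$. It is open in a real vector bundle over $\sP$, and dense in each fibre. The projection $\sR\to\Lambda_\RR$ is a submersion, see \cite[\S 5.3.4]{Voi03}. We call the connected components of its fibres \emph{leaves}. We also view them as submanifolds of $\sP$ of codimension $8$.

Let $\Delta\subset\sP$ be a complex submanifold. The implicit function theorem gives two more facts.
\begin{enumerate}[label=(G\arabic*)]
\item The pairs $(b,\mu)$ with $b\in\Delta$ and $\mu$ regular along $\Delta$ map submersively to $\Lambda_\RR$. In particular, those with $\mu$ rational are dense among them.
\item If $(b,\mu)$ is such a pair, the leaf through any nearby point $(b',\mu')$ of $\sR$ meets $\Delta$ at a point near $b$, where $\mu'$ is regular along $\Delta$. If $\Delta$ is itself a leaf, this remains true for nearby leaves in place of $\Delta$.
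\end{enumerate}

The locus in $\sP$ where a class of $\Lambda$ is algebraic is a countable union of closed analytic subsets. So a class that is algebraic on an open part of an irreducible analytic subset is algebraic on all of it.

Finally, there is an integer $n\ge1$ such that $n$ times any integral Hodge class of degree $4$ on any $X_b$ is algebraic. Indeed, the geometric generic member of the family is rationally connected. So some multiple $n$ of its diagonal has a Bloch--Srinivas decomposition \cite{BS83}. This decomposition specializes to every $X_b$, and the assertion follows from the Lefschetz theorem on $(1,1)$-classes.

\begin{proof}[Proof of Theorem \ref{main1}]
Since $X$ contains lines, only degree $4$ needs proof. The statement on unramified cohomology then follows from \cite{CTV12}. For a coset $\varepsilon\in\Lambda/n\Lambda$, put:
\[
\sR^\circ_\varepsilon=\{(b,s\beta)\in\sR\mid b\in\sP_7,\ s>0,\ \beta\in\varepsilon\text{ algebraic on }X_b\},
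\]
and let $\sR_\varepsilon$ be its closure in $\sR$. The argument has four steps.

\begin{step}\label{step:leaves}
Show that $\sR_\varepsilon$ is a union of leaves.
\end{step}

Let $(b,s\beta)\in\sR_\varepsilon^\circ$. By Proposition \ref{variational} with $\alpha=\beta$, the class $\beta$ is algebraic along the whole leaf through this point. The points of the leaf that lie over $\sP_7$ are dense in it, so the leaf is contained in $\sR_\varepsilon$. Thus $\sR_\varepsilon$ is the closure of a union of leaves. As $\sR\to\Lambda_\RR$ is a submersion, it is again a union of leaves.

\begin{step}\label{step:open}
Show that $\sR_\varepsilon$ is either empty or equal to $\sR$.
\end{step}

We begin with an observation. Let $\alpha\in\varepsilon$ be algebraic along a submanifold $\Delta$ in which $\Delta\cap\sP_7$ is dense. Then:
\begin{equation}\label{along}
(b,\nu)\in\sR_\varepsilon\qquad\text{whenever $b\in\Delta$ and $\nu$ is regular along $\Delta$ at $b$.}
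\end{equation}
Indeed, by (G1) we may assume that $b\in\sP_7$ and that $\nu$ is rational. If $m\nu\in n\Lambda$, then $\alpha+m\nu$ lies in $\varepsilon$ and is algebraic on $X_b$. So $(b,\nu+\alpha/m)\in\sR^\circ_\varepsilon$ for all large such $m$, and \eqref{along} follows.

Now let $(b,\mu)\in\sR_\varepsilon$, and let $\mu'$ be regular at $b$ along the leaf of $(b,\mu)$. Choose a point $(b_1,s\beta)\in\sR^\circ_\varepsilon$ close to $(b,\mu)$, and let $\Delta$ be its leaf. By (G2), $\Delta$ meets the leaf of $(b,\mu')$ at a point near $b$, where $\mu'$ is regular along $\Delta$. By Step \ref{step:leaves}, we can apply \eqref{along} to $\beta$ and $\Delta$. Using (G2) again, every leaf that passes near $(b,\mu')$ contains a point of $\sR_\varepsilon$. So $(b,\mu')$ lies in the interior of $\sR_\varepsilon$.

By Lemma \ref{green} such classes $\mu'$ are dense, so $\sR_\varepsilon$ contains the whole fibre of $\sR$ over $b$. Hence $\sR_\varepsilon$ is the preimage of a subset of $\sP$. The map $\sR\to\sP$ is open and surjective, so this subset is closed. It is also open, since each of its points lies under an interior point of $\sR_\varepsilon$. As $\sP$ is connected, the assertion follows.

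\begin{step}\label{step:monodromy}
Show that $\sR_\varepsilon=\sR$ for all $\varepsilon$.
\end{step}

Let $\Lambda'\subset\Lambda$ be the union of the cosets $\varepsilon$ with $\sR_\varepsilon=\sR$. It is invariant under monodromy. By \eqref{along} and Lemma \ref{green}, it contains every class that is algebraic along a submanifold of $\sP_7$ of codimension at most $8$. In particular it contains $0$.

Let us check that $\Lambda'$ is a subgroup. Take two cosets $\varepsilon,\varepsilon'\subset\Lambda'$. Some $\beta\in\varepsilon$ is algebraic along an open part $\Delta\subset\sP_7$ of a leaf. Choose $b\in\Delta$ and $\mu$ regular along $\Delta$ at $b$. Since $(b,\mu)\in\sR_{\varepsilon'}$, (G2) and Step \ref{step:leaves} give a class $\beta'\in\varepsilon'$ that is algebraic and regular at some point of $\Delta$. For $m\gg0$ the class $\beta+(1+mn)\beta'$ is then algebraic and regular at that point. So $\varepsilon+\varepsilon'\subset\Lambda'$, which suffices because $\Lambda/n\Lambda$ is finite.

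Next we show that $\Lambda'$ contains the class of a plane $\Pi$. A general pair $(q,c)$ vanishing on $\Pi$ has $q$ of rank $7$, and defines a fourfold that is smooth away from $\Pi$. It is smooth along $\Pi$ as well, since a general map $\sO_\Pi(-2)\oplus\sO_\Pi(-3)\to\sO_\Pi(-1)^4$ drops rank only in codimension $3$. On any smooth $X\supset\Pi$, the normal bundle of $\Pi$ has total Chern class:
\[
\frac{(1+h)^4}{(1+2h)(1+3h)}=1-h+5h^2.
\]
So $\Pi^2=5$, while two distinct planes have intersection number $0$, $1$ or $-2$. Hence $X$ contains finitely many planes. Containing a given plane imposes $6+10$ conditions, and the planes of $\PP^6$ form a family of dimension $12$. Thus $\Pi$ is algebraic along a submanifold of $\sP_7$ of codimension $4$, and $\Pi\in\Lambda'$.

The lattice spanned by $h^2$ and $\Pi$ has discriminant $6\cdot5-1=29$. This is square-free, so the lattice is primitive in the unimodular lattice $\Lambda$. Therefore some element of $\Lambda_0=(h^2)^\perp$ has intersection number $1$ with $\Pi$.

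By Lefschetz theory for cubic sections of a smooth quadric fivefold, $\Lambda_0$ is generated by vanishing cycles, and these are conjugate up to sign \cite[Chapters 2 and 3]{Voi03}. The Picard--Lefschetz formula gives $(\Pi\cdot\delta)\delta\in\Lambda'$ for every vanishing cycle $\delta$. By conjugacy, $(\Pi\cdot\delta)\Lambda_0\subset\Lambda'$. The integers $\Pi\cdot\delta$ generate $\ZZ$, so $\Lambda_0\subset\Lambda'$. Since $\Pi\cdot h^2=1$, we get $\Lambda'\supset\Lambda_0+\ZZ\Pi=\Lambda$.

\begin{step}
Conclude that every integral Hodge class is algebraic.
\end{step}

Let $\alpha\in\Lambda$ and let $\Delta$ be an irreducible component of $\NL(\alpha)$, with its reduced structure. It has codimension at most $8$. Choose a smooth point $b$ of $\Delta$ near which $\Delta$ lies in a single stratum $\sP_k$. By Lemma \ref{green} there is a real class $\mu$ that is regular along $\Delta$ at $b$.

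By Step \ref{step:monodromy}, $(b,\mu)\in\sR_\varepsilon$ for $\varepsilon=\alpha+n\Lambda$. So (G2) and Step \ref{step:leaves} give a point $b'\in\Delta$ near $b$ and a class $\beta\in\alpha+n\Lambda$ that is algebraic on $X_{b'}$ and regular along $\Delta$. In particular $\beta$ is regular along $\sP_k$.

On $X_{b'}$ the difference $\alpha-\beta$ is $n$ times an integral Hodge class, so $\alpha$ is algebraic there. By Proposition \ref{variational}, $\alpha$ is algebraic on a neighbourhood of $b'$ in $\Delta$. Hence it is algebraic at every point of $\Delta$.
\end{proof}

\end{document}
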